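\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\st}{{*}}

\title{All poset tournaments and all permutation graphs satisfy the Erd\H{o}s--Hajnal Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tournament is a \emph{poset tournament} if its vertices can be ordered so that the backward edges form a transitive relation. We prove that for every poset tournament $H$ there is $\epsilon(H)>0$ such that every $n$-vertex $H$-free tournament has a transitive subtournament on at least $n^{\epsilon(H)}$ vertices. Poset tournaments include all galaxies, all two-colorable tournaments and the seven-vertex Paley tournament. The same proof shows that graphs excluding one comparability graph and the complement of another have cliques or independent sets of polynomial size. In particular, every permutation graph satisfies the Erd\H{o}s--Hajnal Conjecture. The known theorems for the bull, for all paths and for graphs of bounded VC-dimension are special cases.
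\end{abstract}

\noindent{\bf Keywords:} the Erd\H{o}s--Hajnal Conjecture, poset tournaments, permutation graphs, comparability graphs, Ramsey theory

\section{Introduction}

This paper is about the question of which tournaments $H$ have a positive EH coefficient, that is, for which $H$ all $H$-free tournaments have transitive subtournaments of polynomial size. Choromanski \cite{chor} bounded the coefficient from below for all the prime tournaments then known to have a positive one. Apart from finitely many examples these were galaxies, whose backward edges form a forest of stars. Since then the conjecture has been proved for all two-colorable tournaments \cite{nss6} and, in the undirected setting, for all paths \cite{nguyen,hzz}.

We show that it is enough for the backward edges to form a partial order. There is no restriction on the height, the width or the dimension of this order. The proof treats tournaments and undirected graphs together. For graphs it replaces a number of separate arguments, each designed for a particular forbidden graph or family, by a single one.

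\subsection{Notation}

A \emph{structure} is a finite tournament or a finite undirected graph. Within one statement all structures are of the same kind. We write $|G|$ for the number of vertices of $G$. We put $a(u,v)=1$ if there is an edge from $u$ to $v$, and $a(u,v)=0$ otherwise. For distinct $u,v$ the value $a(u,v)$ determines $a(v,u)$. A vertex $y$ \emph{distinguishes} $u$ and $u'$ if $a(y,u)\ne a(y,u')$. It is \emph{mixed} on a set if it distinguishes two of its members.

Substructures and copies are always induced, and $G$ is \emph{$H$-free} if it contains no copy of $H$. A class is \emph{hereditary} if it is closed under isomorphism and taking substructures. We denote by $\hom(G)$ the largest size of a transitive subtournament if $G$ is a tournament, and of a clique or independent set if $G$ is a graph. We write $[p]=\{1,\dots,p\}$.

\subsection{The Conjecture and the substitution procedure}

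A class $\G$ has the \emph{EH property} if there is $\epsilon>0$ such that $\hom(G)\ge|G|^{\epsilon}$ for all $G\in\G$. The following is due to Erd\H{o}s and Hajnal \cite{eh} for graphs. Alon, Pach and Solymosi \cite{aps} showed that the version for tournaments is equivalent.

\begin{conjecture}
For every structure $H$ the class of $H$-free structures has the EH property.
\end{conjecture}

To \emph{substitute} $K'$ for a vertex $v$ of $K$ is to replace $v$ by a copy of $K'$, each vertex of which is joined to the rest of $K$ as $v$ was. Given a hereditary class $\G$, call a structure $K$ \emph{tame} if the $K$-free members of $\G$ have the EH property. Substructures of tame structures are tame. By the argument of \cite{aps}, recalled in the Appendix, tameness is preserved by substitution.

\section{Main results and related work}

The families in the first three theorems are defined in Section~\ref{sec:families}.

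\begin{theorem}\label{thm:tour}
For every poset tournament $H$ there is $\epsilon(H)>0$ such that every $n$-vertex $H$-free tournament has a transitive subtournament on at least $n^{\epsilon(H)}$ vertices.
\end{theorem}

Removing transitive sets one at a time, we see that these tournaments have chromatic number $O(n^{1-\epsilon})$ for some $\epsilon>0$ depending only on $H$. The undirected counterpart is as follows.

\begin{theorem}\label{thm:graph}
Let $H_1$ be a comparability graph and let $H_2$ be the complement of a comparability graph. Then the graphs that are both $H_1$-free and $H_2$-free have the EH property.
\end{theorem}

\begin{theorem}\label{thm:perm}
Every permutation graph satisfies the Erd\H{o}s--Hajnal Conjecture.
\end{theorem}

The proof goes through an intermediate property. A family of disjoint nonempty vertex sets of equal size, with union $S$, is an \emph{$x$-twin family} if any two vertices of the same set are distinguished by at most $x|S|$ vertices of $S$. A class $\G$ has the \emph{twin property} if there are $T,x_0>0$ such that, for $0<x<x_0$, every $G\in\G$ with $|G|\ge x^{-T}$ has an $x$-twin family consisting of at least $1/x$ sets, each of size at least $x^T|G|$.

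A \emph{labeled poset} $P$ is a partial order $<_P$ on some $[p]$ such that $i<_Pj$ implies $i<j$. For $c\in\{0,1\}$ let $P^c$ be the structure on $[p]$ in which, for $i<j$, we have $a(i,j)=c$ exactly when $i<_Pj$.

\begin{theorem}\label{thm:twin}
For every labeled poset $P$, the structures that are both $P^0$-free and $P^1$-free have the twin property.
\end{theorem}

\begin{theorem}\label{thm:eh}
A hereditary class that omits some structure and has the twin property has the EH property.
\end{theorem}

For general $H$ the best published bound is $\hom(G)\ge\exp(c\sqrt{\log n\log\log n})$, where $n=|G|$ \cite{bnss}. For tournaments the conjecture was proved for galaxies by Berger, Choromanski and Chudnovsky \cite{bcc}. Nguyen, Scott and Seymour proved it for tournaments built by substitution and by adding vertices of indegree or outdegree at most one \cite{nss4}, and for two-colorable tournaments \cite{nss6}. All of these are poset tournaments. So is the seven-vertex Paley tournament, which belongs to none of these families and which, as far as we know, was an open case.

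For graphs, Theorem~\ref{thm:perm} contains the results on the bull \cite{cs}, the five-vertex path \cite{nss7}, the six-vertex graphs of \cite{hjz,tn}, and all paths \cite{nguyen,hzz}. A class of bounded VC-dimension omits a bipartite graph and the complement of one, so Theorem~\ref{thm:graph} contains the EH property of such classes \cite{nss6}. Our results do not cover the five-cycle \cite{csss}. They are also only qualitative: the coefficients we get are far smaller than those of \cite{chor} for galaxies.

Several ingredients have earlier sources. Twin families were applied to the conjecture by Fox, Pach and Suk \cite{fps}, under the assumption of bounded VC-dimension, and the twin property is close to the purity of \cite{nguyen}. The last step in the proof of Theorem~\ref{thm:eh} is the iterative sparsification of \cite{nss4,nss6}. Coding posets by parameter words, as in Lemma~\ref{lem:words}, appears in the work of Hubi\v{c}ka \cite{hub}. Lemma~\ref{lem:code} is a variant of the lower bound for one-way Las Vegas communication of Hromkovi\v{c} and Schnitger \cite{hs}.

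The remaining sections are arranged as follows:
\begin{itemize}
\item Section~\ref{sec:families} describes the families of tournaments and graphs,
\item Section~\ref{sec:tools} contains three tools,
\item Section~\ref{sec:twin} proves Theorem~\ref{thm:twin},
\item Section~\ref{sec:eh} proves Theorem~\ref{thm:eh},
\item Section~\ref{sec:end} deduces Theorems~\ref{thm:tour}, \ref{thm:graph} and \ref{thm:perm},
\item the Appendix recalls the substitution argument.
\end{itemize}

\section{Poset tournaments and permutation graphs}\label{sec:families}

A \emph{poset tournament} is a tournament isomorphic to $P^0$ for some labeled poset $P$. Thus $j\to i$ when $i<_Pj$, and all other edges go forward. The notion comes from \cite{cklst}. Here are some examples.

If $H$ is the union of two transitive sets, list one after the other, each in its transitive order. The backward edges then form a poset of height at most two. This covers galaxies and, more generally, all tournaments whose backward edges form a forest.

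Poset tournaments are closed under substitution, because posets are. An ordering has transitive backward edges exactly when there are no $i<j<k$ with $k\to j\to i\to k$. This condition survives cyclic shifts, so any given vertex $u$ can be placed first. We may then append a last vertex whose only outneighbor is $u$. Hence one can add a vertex of outdegree at most one, and symmetrically a vertex of indegree at most one.

The Paley tournament has vertices $0,\dots,6$, with $i\to j$ when $j-i\in\{1,2,4\}$ modulo $7$. In the natural order its backward pairs are $03,14,25,36,05,16,06$. The only two that form an increasing path are $03$ and $36$, and $06$ is also backward. So it is a poset tournament.

A \emph{comparability graph} is a graph isomorphic to some $P^1$, and its complement is then $P^0$. A \emph{permutation graph} is the graph of inversions of a permutation. A graph is a permutation graph if and only if both it and its complement are comparability graphs \cite{ple}.

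\section{Tools}\label{sec:tools}

Let $Q_M$ be the set of words in $\{\st,0,1\}^M$ that contain a $1$. Write $u\lhd v$ if $v\ne u$ and $v$ is obtained from $u$ by replacing some letters $\st$ by $0$ or $1$. This is a partial order. The lexicographic order $\prec$, with $\st\prec0\prec1$, is a linear extension of it. Two words are \emph{disjoint} if in every position at least one of them has a $0$.

\begin{lemma}\label{lem:words}
For every labeled poset $P$ and every $k$ there is $M$ with the following property. Let $G$ be $P^0$-free and $P^1$-free, let $f:Q_M\to V(G)$ be injective, and let $\chi:Q_M\to\{0,1\}$. Then there are a chain $u_1\lhd\dots\lhd u_k$, pairwise disjoint words $v_1\prec\dots\prec v_k$, and $s\in\{0,1\}$, such that $\chi$ is constant on all these words and
\[
a(f(u_i),f(u_j))=a(f(v_i),f(v_j))=s\qquad(i<j).
\]
\end{lemma}

\begin{proof}
The \emph{type} of an ordered pair of words $(u,v)$ is the list of letter pairs other than $00$ that it displays, in order of first appearance. The type determines whether $u\lhd v$, whether $u\prec v$, and whether $u,v$ are disjoint. We use five types:
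\begin{gather*}
\tau_0=(\st0,0\st,01,10),\qquad \tau_1=(\st0,0\st,\st\st,01,10),\qquad \tau_2=(\st0,0\st,\st\st,\st1,1\st),\\
\tau_3=(\st0,0\st,\st\st,\st1,1\st,11),\qquad \tau_4=(\st0,\st\st,\st1,11).
\end{gather*}
Type $\tau_0$ implies that the words are disjoint and $u\prec v$. Type $\tau_4$ implies $u\lhd v$.

Let $p=\max(k,|P|)$. We describe four arrays with rows indexed by $[p]$, by listing their columns. The column $\langle\alpha,X,\beta\rangle$ has $\alpha$ in the rows of $X$ and $\beta$ elsewhere. Let $\Delta$ be the sequence of columns $\langle\st,\{l\},0\rangle$ for $l=1,\dots,p$. Let $\Gamma$ be any graph on $[p]$ and $R$ any labeled poset on $[p]$. The types stated are those of the pairs (row $i$, row $j$) with $i<j$.
\begin{enumerate}
\item Take $\Delta$; then $\langle\st,e,0\rangle$ for each edge $e$ of $\Gamma$; then $\langle1,\{l\},0\rangle$ for $l=p,\dots,1$. Nonedges have type $\tau_0$ and edges have type $\tau_1$.
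\item Take $\Delta$; then a column of $\st$'s; then, for $l=p,\dots,1$, the column with $1$ at $l$, with $\st$ at the neighbors of $l$, and with $0$ elsewhere. Nonedges have type $\tau_1$ and edges have type $\tau_2$.
\item Take $\Delta$; then a column of $\st$'s; then $\langle1,\{l\},\st\rangle$ for $l=p,\dots,1$; then $\langle1,e,\st\rangle$ for each edge $e$. Nonedges have type $\tau_2$ and edges have type $\tau_3$.
\item Take $\langle\st,\{i:i\le_Rl\},0\rangle$ for $l=1,\dots,p$; then a column of $\st$'s; then $\langle1,\{i:i\ge_Rl\},\st\rangle$ for $l=p,\dots,1$; then a column of $1$'s. Incomparable pairs have type $\tau_3$ and comparable pairs have type $\tau_4$.
\end{enumerate}
Pad all these arrays with zero columns to a common length $m$. For each row $u$, the pair $(u,u)$ has type $(\st\st,11)$.

An \emph{$l$-parameter word} is a word over $\{0,t_1,\dots,t_l\}$ in which all the $t_i$ occur, and first occur in this order. If $w$ is an $m$-parameter word and $u$ has length $m$, then $w(u)$ is obtained by replacing each $t_i$ by the $i$th letter of $u$. The Graham--Rothschild theorem \cite{gr} says that, for given $l\le m$ and a given number of colors, the following holds for some $M$. For every coloring of the $l$-parameter words of length $M$ there is an $m$-parameter word $w$ of length $M$ such that $w(u)$ has the same color for all $l$-parameter words $u$ of length $m$.

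Pairs of a fixed type with $l$ entries correspond to $l$-parameter words, and $u\mapsto w(u)$ preserves types. Apply the theorem once for each of our six types. For a suitable $M$ we get $w$ such that, for $u,v\in Q_m$ forming one of these types, $a(f(w(u)),f(w(v)))$ and $\chi(w(u))$ depend only on the type. In particular $\chi$ is constant on the images of all rows. Let $s_i$ be the value of $a$ for type $\tau_i$.

If $s_{i-1}\ne s_i$ for some $i\le3$, then array $i$ shows that $G$ contains every structure on $p$ vertices. If $s_3\ne s_4$, then array 4 shows that $G$ contains $P^{s_4}$. Both are impossible, so $s_0=s_4$. Take the $u_i$ from array 4 with $R$ a chain, and the $v_i$ from array 1 with $\Gamma$ empty.
\end{proof}

The next lemma is a partite form of R\"odl's theorem \cite{rodl}, and has the same proof.

\begin{lemma}\label{lem:select}
For every structure $F$, integer $h$ and $\zeta>0$ there is $h'\ge h$ such that for every $\gamma>0$ there is $\delta>0$ with the following property. Let $G$ be $F$-free, $U\subseteq V(G)$ and $s\in\{0,1\}$. Let $y_1,\dots,y_{h'}$ be independent random vertices with pairwise disjoint ranges. Suppose that, with probability at least $\gamma$, they all lie in $U$ and $a(y_i,y_j)=s$ for all $i<j$. Then there are $I\subseteq[h']$ of size $h$ and sets $X_i\subseteq U$ such that
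\[
\Prob(y_i\in X_i)\ge\delta\quad(i\in I),\qquad
\Prob\big(a(y_i,y_j)\ne s\mid y_i\in X_i,\ y_j\in X_j\big)\le\zeta\quad(i<j\text{ in }I).
\]
\end{lemma}

\begin{proof}
Let $h'$ be at least $h$ and at least the Ramsey number $R(h,|F|)$. Put $\gamma'=\gamma/(4h'^2)$, and let $\rho$ be sufficiently small. Apply Szemer\'edi's regularity lemma to the $h'$ ranges, weighted by the distributions. We partition each range into boundedly many parts, each inside $U$ or disjoint from it, so that any two of the $y_i$ fall into a pair of parts that is not $\rho$-regular with probability at most $\rho$.

For small $\delta$, each of the following has probability at most $\gamma/4$: some pair falls into an irregular pair of parts; some $y_i$ falls into a part of measure below $\delta$; some pair with $a(y_i,y_j)=s$ falls into parts between which the value $s$ has density below $\gamma'$. So there are parts $X_1,\dots,X_{h'}\subseteq U$ of measure at least $\delta$ that are pairwise $\rho$-regular, with all densities at least $\gamma'$. If $|F|$ of them had all densities at most $1-\zeta$, the counting lemma would give a copy of $F$. Hence $h$ of them have all densities above $1-\zeta$.
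\end{proof}

A \emph{message} is a partial function from the positive integers to $\{0,1\}$. It is \emph{consistent} with a binary string if they agree wherever both are defined. Let $\mathcal M$ be a nonempty finite set of messages and let $0<\eta<1$. Call a string \emph{hidden} if there is a probability distribution on its positions that gives measure at most $\eta$ to the domain of every consistent message in $\mathcal M$.

\begin{lemma}\label{lem:code}
A prefix-free set of strings, none of them hidden, has at most $|\mathcal M|^{1/\eta}$ members.
\end{lemma}

\begin{proof}
We may assume that the set has at least two members, so that all are nonempty. By the minimax theorem, each member has a distribution on consistent messages under which each of its positions is in the domain with probability at least $\eta$. Let $B$ be a uniformly random member, and draw a message $L$ from its distribution.

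Condition on $B$ extending a given proper prefix of a member, and let $b$ be the next bit. Given $b=v$, the message assigns $v$ to this position with some probability $p_v\ge\eta$, and it never assigns $1-v$. When $L$ assigns $v$, output $v$ with probability $\eta/p_v$; in all other cases output nothing. This reveals $b$ with probability $\eta$, independently of $b$. So, under the conditioning, the mutual information $I(L;b)$ is at least $\eta$ times the entropy of $b$. Summing over prefixes by the chain rule, we find that $I(L;B)$ is at least $\eta$ times the entropy of $B$. Since $I(L;B)\le\log|\mathcal M|$, the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:twin}}\label{sec:twin}

For $S\subseteq V(G)$ let $d_S(u,u')$ be the fraction of vertices of $S$ that distinguish $u$ and $u'$. This is a pseudometric. Given $x$ and $T$, call $u\in S$ \emph{heavy} if at least $x^T|S|$ vertices $u'\in S$ satisfy $d_S(u,u')\le x$. Call $S$ \emph{$(x,T)$-clustered} if $|S|\ge x^T|G|$ and at least half of its vertices are heavy.

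Our aim is to find a clustered set. If there is none, we first find a vertex $o$ and a supply of random vertices whose adjacency to $o$ can be switched without changing their adjacency to a few other vertices. We use them to build two random copies of a poset $Q_M$, one from the top down and one from the bottom up. A fixed point argument ties the two constructions together, and Lemma~\ref{lem:words} then gives a contradiction.

Fix positive integers $n,N$ and put $\eta=1/(8n)$. Define $c_n,\dots,c_1$, in this order, by
\[
e_k=c_{k+1}+\dots+c_n,\qquad c_k=2^{n+e_k+1}/\eta .
\]
For sets $W_1,\dots,W_n$ we write $W_{<k}=W_1\cup\dots\cup W_{k-1}$ and $W=W_1\cup\dots\cup W_n$. We call the indices $k\in[n]$ \emph{levels}.

\begin{lemma}\label{lem:anchor}
There are $T\ge2$ and $x_0>0$, depending only on $n$ and $N$, with the following property. Suppose that $x<x_0$ and that a nonempty structure $G$ has no $(x,T)$-clustered set. Then there are a vertex $o$, disjoint sets $W_1,\dots,W_n\subseteq V(G)\setminus\{o\}$ and, for each $k$ and each $A\subseteq W_{<k}$ with $|A|\le nN$, a set $Y_{k,A}\subseteq W_k$ carrying a probability distribution $\lambda_{k,A}$, such that the following hold.
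\begin{enumerate}
\item[(i)] $a(w,y)=a(w,o)$ for all $w\in A$ and $y\in Y_{k,A}$.
\item[(ii)] Let $Z$ be a random set consisting of at most $e_k$ fixed vertices of $W$ and of independent samples from distributions $\lambda_{j,A_j}$, at most one for each $j<k$. Then there is a fixed set $C\subseteq Y_{k,A}$ with $|C|\le c_k$ such that, if $y$ is drawn from $\lambda_{k,A}$ independently of $Z$, then with probability at least $1-2\eta$ some $y'\in C$ satisfies
\[
a(y',o)\ne a(y,o)\qquad\text{and}\qquad a(y',z)=a(y,z)\ \text{ for all }z\in Z .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Call a quantity \emph{polynomial} if it is at most $x^{-b}$ for some $b$ depending only on $n$ and $N$. Finitely many such exponents occur below. We choose $T$ sufficiently large compared with all of them, and then $x_0\le1/2$ sufficiently small. Since $V(G)$ is not clustered, $|G|>x^{-T}$.

\smallskip\noindent\emph{Samples.} The \emph{trace} of a vertex $v$ on an ordered set $Y$ is the binary string $(a(y,v))_{y\in Y}$. Let $|S|\ge x^T|G|$, and let $Y$ consist of $\lfloor x^{-2}\rfloor$ independent uniform samples from $S$. If $u\in S$ is not heavy, the expected number of vertices of $S$ with the same trace as $u$ is at most
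\[
\big(x^T+(1-x)^{\lfloor x^{-2}\rfloor}\big)|S|\le2x^T|S|.
\]
More than half of the vertices of $S$ are not heavy. By Markov's inequality there are $Y,\Omega\subseteq S$ such that
\begin{equation}\label{eq:sample}
|Y|\le x^{-2},\quad|\Omega|\ge|S|/4,\quad\text{and at most $4x^T|G|$ vertices of $\Omega$ have any one trace on $Y$.}
\end{equation}

\smallskip\noindent\emph{The sets $W_k$.} Suppose that $W_{<k}$ is defined and has polynomial size. For each $A\subseteq W_{<k}$ with $|A|\le nN$ and each trace on $A$, form the \emph{class} of all vertices outside $W_{<k}$ with that trace. The number $K_k$ of classes is polynomial. From each class repeatedly remove a set $\Omega$ given by \eqref{eq:sample}, with $S$ the part of the class that remains, until fewer than $|G|/(4nK_k)$ vertices remain. This produces polynomially many pairs $(Y,\Omega)$, which we call the \emph{pairs of level $k$}. Let $W_k$ be the union of their sets $Y$. It has polynomial size and is disjoint from $W_{<k}$. Over all levels and classes, at most $|G|/4$ vertices are left as remainders.

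\smallskip\noindent\emph{The distributions.} Now that all of $W$ is defined, we construct for $k=1,\dots,n$ a collection $\mathcal L_k$ of polynomially many distributions. A \emph{test} of level $k$ is the law of a random set $Z$ as in (ii), with the samples drawn from members of $\mathcal L_j$, $j<k$. There are polynomially many tests. Say that a set $C$ \emph{matches} $y$ if some $y'\in C$ has $a(y',z)=a(y,z)$ for all $z\in Z$. This is an event depending on $Z$.

Fix a pair $(Y,\Omega)$ of level $k$. Given a test and sets $C^0,C^1\subseteq Y$ of size at most $c_k/2$, give $y\in Y$ the label $1-b$ whenever
\[
\Prob(C^b\text{ does not match }y)>\eta\qquad(b=0,1).
\]
If no vertex gets both labels, this defines a message, whose positions are the members of $Y$. Let $\mathcal M$ consist of these messages and the empty one. Its size has a polynomial bound $M_k$ that is common to all pairs of level $k$. Let $1/\theta_k$ be $4nM_k^{1/\eta}$ times the number of pairs of level $k$. This too is polynomial, so $\theta_k\ge4x^T$.

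The \emph{code} of $v\in\Omega$ is the shortest prefix of its trace on $Y$ that is shared by at most $\theta_k|G|$ vertices of $\Omega$. It exists by \eqref{eq:sample}. The codes form a prefix-free set. There are at most $1+2|Y|/\theta_k$ of them, because at most $1/\theta_k$ strings of each length are proper prefixes of codes. For each hidden code choose a distribution on $Y$ witnessing this, and put it into $\mathcal L_k$. Done for all pairs of level $k$, this gives polynomially many distributions.

By Lemma~\ref{lem:code}, at most $\theta_k|G|M_k^{1/\eta}$ vertices of $\Omega$ have a code that is not hidden. Over all pairs of all levels these are at most $|G|/4$ vertices.

\smallskip\noindent\emph{The vertex $o$.} As $|W|<|G|/4$, we can choose $o\notin W$ that lies in no remainder and all of whose codes are hidden. Given $k$ and $A$, the vertex $o$ lies in one class associated with $A$, and so in $\Omega$ for one of the pairs $(Y,\Omega)$ taken from this class. Put $Y_{k,A}=Y$, and let $\lambda_{k,A}$ be the distribution chosen for the code of $o$. Since $Y$ is contained in the class, (i) holds.

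For (ii), fix a test. For $b=0,1$ start with $C^b=\emptyset$. While some $y\in Y$ with $a(y,o)=b$ is unmatched by $C^b$ with probability greater than $\eta$, add it to $C^b$. Each addition raises the expected number of distinct patterns $(a(y',z))_{z\in Z}$, $y'\in C^b$, by more than $\eta$. Hence we stop with $|C^b|\le2^{n+e_k}/\eta=c_k/2$. At that point no $y$ with $a(y,o)=b$ gets the label $1-b$. So the test and $C^0,C^1$ define a message consistent with the code of $o$.

A vertex $y$ drawn from $\lambda_{k,A}$ is therefore unlabeled with probability at least $1-\eta$. An unlabeled $y$ is matched by $C^{1-a(y,o)}$ with probability at least $1-\eta$. Thus $C=C^0\cup C^1$ satisfies (ii).
\end{proof}

\begin{lemma}\label{lem:cluster}
For every labeled poset $P$ there are $T\ge2$ and $x_0>0$ such that, for $x<x_0$, every nonempty structure that is $P^0$-free and $P^1$-free has an $(x,T)$-clustered set.
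\end{lemma}

\begin{proof}
We choose constants in the following order.
\begin{itemize}
\item Let $Q'$ be the poset $Q_M$ given by Lemma~\ref{lem:words} for $k=2$, and let $h=|Q'|\ge2$.
\item Let $h'$ be given by Lemma~\ref{lem:select} for $F=P^0$, $h$ and $\zeta=1/h^2$.
\item Let $Q$ be the poset given by Lemma~\ref{lem:words} for $k=h'$, and let $n=|Q|$. We identify $(Q,\prec)$ with $[n]$, so that the words of $Q$ are the levels.
\item Let $\delta$ be given by Lemma~\ref{lem:select} for $\gamma=n^{-h'}/8$.
\item Let $D=2\binom nh$, and choose $N$ so that $\beta=D/\sqrt N$ satisfies $h^3\beta<\delta^h/2$.
\item Let $T,x_0$ be given by Lemma~\ref{lem:anchor}.
\end{itemize}
Suppose that $G$ is $P^0$-free and $P^1$-free and has no $(x,T)$-clustered set, and apply Lemma~\ref{lem:anchor}.

An \emph{input} of level $k$ is a subset of $W_{<k}$ of size at most $n$. A \emph{context} of level $k$ is a sequence of $N$ inputs. Let $\pi=(\pi_1,\dots,\pi_n)$, where $\pi_k$ is a distribution on the inputs of level $k$. We describe two experiments depending on $\pi$, and then choose $\pi$.

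\smallskip\noindent\emph{The downward experiment.} Independently for each $k$, draw a context from $\pi_k^N$, let $A_k$ be the union of its inputs, and draw $y_k^+$ from $\lambda_{k,A_k}$. Define sets $C_n,\dots,C_1$ in this order. The set $C_k$ is given by Lemma~\ref{lem:anchor}(ii) for $A=A_k$ and
\[
Z_k=\{y_j^+:j\lhd k\}\ \cup\bigcup_{r:\,k\lhd r}C_r ,
\]
where the contexts are regarded as fixed. We select it by a fixed rule from $A_k$, the $A_j$ with $j\lhd k$, and the $C_r$ with $k\lhd r$. In particular $C_k$ depends only on contexts, and not on the vertices $y_j^+$.

Let $y_k^-$ be the first vertex of $C_k$, in a fixed order of $V(G)$, such that $a(y_k^-,o)\ne a(y_k^+,o)$ and $a(y_k^-,z)=a(y_k^+,z)$ for all $z\in Z_k$. If there is none, we put $y_k^-=y_k^+$ and say that the experiment \emph{fails}. It fails with probability at most $2\eta n=1/4$. If it does not fail, then
\begin{equation}\label{eq:chain}
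a(y_j^-,y_k^-)=a(y_j^+,y_k^-)=a(y_j^+,y_k^+)\qquad\text{whenever }j\lhd k .
\end{equation}
The first equality holds because $y_k^-\in C_k\subseteq Z_j$. The second holds because $y_j^+\in Z_k$ and vertices of different levels are distinct.

The vertices $y_k^+$ are independent. The vertex $y_k^-$ is determined by the contexts and vertices $y_j^+$ of the words $j$ that have a common upper bound with $k$ in $Q$. Such a word $j$ has a $1$ in some position, and in every such position $k$ has $1$ or $\st$. So no $j$ has this relation to two disjoint words. Therefore \emph{the vertices $y_k^-$ of pairwise disjoint words $k$ are independent}.

For $\sigma\in\{+,-\}$ let $\mu_k^\sigma$ be the law of $y_k^\sigma$. For any context $\mathbf A$ of level $k$, let $\kappa_k^\sigma(\mathbf A)$ be the law of $y_k^\sigma$ when the context of level $k$ is set to $\mathbf A$ and the rest of the experiment is unchanged. It is supported on $Y_{k,A}$, where $A$ is the union of $\mathbf A$, and it depends continuously on $\pi$. Its average over $\mathbf A\sim\pi_k^N$ is $\mu_k^\sigma$.

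\smallskip\noindent\emph{The upward experiment.} This is specified by a sign $\sigma$ and a strictly increasing map $\phi:(Q',\prec)\to[n]$, so there are $D$ versions. We draw vertices $f(u)\in W_{\phi(u)}$, $u\in Q'$, along any linear extension of $\lhd$. To draw $f(u)$, put $k=\phi(u)$ and
\[
R_u=\{f(v):v\lhd u\}.
\]
Draw a context from $\pi_k^N$ and replace a uniformly random one of its $N$ entries by $R_u$, obtaining $\mathbf A$. Then draw $f(u)$ from $\kappa_k^\sigma(\mathbf A)$. Fresh randomness is used for each $u$, so the law of $f$ does not depend on the linear extension. By Lemma~\ref{lem:anchor}(i),
\begin{equation}\label{eq:up}
a(f(v),f(u))=a(f(v),o)\qquad\text{whenever }v\lhd u .
\end{equation}

\smallskip\noindent\emph{The choice of $\pi$.} Let $\pi_k'$ be the average, over the $D$ versions, of the law of $R_{\phi^{-1}(k)}$. Here we use the empty input when $k$ is not in the image of $\phi$. The map $\pi\mapsto\pi'$ is a continuous map from a product of finite-dimensional simplices to itself. By Brouwer's theorem it has a fixed point, and from now on $\pi$ is such a point. In every version the law of $R_u$ is then at most $D\pi_{\phi(u)}$ pointwise.

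Fix a version, a word $u$, its level $k$, and a function $g:W_k\to[0,1]$. Let $F(\mathbf A)$ be the mean of $g$ under $\kappa_k^\sigma(\mathbf A)$, and let $F_i(R)$ be the mean of $F$ when entry $i$ is $R$ and the others are drawn from $\pi_k$. Under $\pi_k^N$ the centered versions of the $F_i$ are orthogonal projections of $F$ to mutually orthogonal subspaces. So their variances sum to at most $1$. Hence $\frac1N\sum_iF_i$ has mean $\mu_k^\sigma(g)$ and variance at most $1/N$ under $\pi_k$. Its value at $R_u$ is the conditional mean of $g(f(u))$ given the vertices drawn earlier. It follows that, for every $[0,1]$-valued function $\Xi$ of the vertices drawn before $f(u)$,
\begin{equation}\label{eq:pad}
\big|\,\E[\Xi\cdot g(f(u))]-\E[\Xi]\,\mu_k^\sigma(g)\,\big|\le D/\sqrt N=\beta .
\end{equation}

\smallskip\noindent\emph{Using the downward experiment.} Take an outcome that does not fail. Apply Lemma~\ref{lem:words} to the map $k\mapsto y_k^-$ with $\chi(k)=a(y_k^+,o)$. We get a chain of $h'$ words, a set of $h'$ pairwise disjoint words, a value $s$, and a common value $b$ of $\chi$. If $s\ne b$, then by \eqref{eq:chain} the vertices $y_k^+$ of the chain have value $b$ towards $o$ and value $1-b$ among themselves. If $s=b$, then the vertices $y_k^-$ of the disjoint words have value $1-b$ towards $o$ and value $b$ among themselves.

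In both cases there are a sign $\sigma$, a value $c$, and levels $k_1<\dots<k_{h'}$ for which the random variables $y_{k_i}^\sigma$ are independent, such that the outcome satisfies
\[
a(y_{k_i}^\sigma,o)=c\quad\text{for all }i,\qquad a(y_{k_i}^\sigma,y_{k_j}^\sigma)=1-c\quad\text{for all }i<j .
\]
There are at most $4n^{h'}$ choices of $\sigma$, $c$ and the levels. For one of them this event has probability at least $\gamma$. Apply Lemma~\ref{lem:select} with $U=\{y:a(y,o)=c\}$, and let $\phi$ map $Q'$ increasingly onto the $h$ selected levels. Write $\nu_u=\mu_{\phi(u)}^\sigma$. We obtain sets $X_u\subseteq U$ with $\nu_u(X_u)\ge\delta$ such that, for $u\prec v$,
\begin{equation}\label{eq:dense}
(\nu_u\times\nu_v)\{(y,y')\in X_u\times X_v:a(y,y')=c\}\le\nu_u(X_u)\nu_v(X_v)/h^2 .
\end{equation}

\smallskip\noindent\emph{Using the upward experiment.} Run the version $(\sigma,\phi)$. Let $\mathcal E$ be the event that $f(u)\in X_u$ for all $u$, and put $p=\prod_u\nu_u(X_u)\ge\delta^h$. Applying \eqref{eq:pad} to each word, from last to first, gives $\Prob(\mathcal E)\ge p-h\beta$. We claim that, for disjoint $u\prec v$,
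\begin{equation}\label{eq:bad}
\Prob\big(\mathcal E\text{ and }a(f(u),f(v))=c\big)\le p/h^2+h\beta .
\end{equation}
Let $I_u$ consist of $u$ and the words below it under $\lhd$, and define $I_v$ likewise. These two sets do not meet, since a $1$ in a common member would appear in both $u$ and $v$. So the restrictions of $f$ to $I_u$ and $I_v$ are independent. Draw these two blocks first. Use \eqref{eq:pad} to replace the indicators of $f(w)\in X_w$ by $\nu_w(X_w)$ for all $w\notin I_u\cup I_v$, from last to first. Next fix the outcome on $I_u$, which does not change the law on $I_v$, and do the same on $I_v$. At $v$ we use the indicator of $\{y'\in X_v:a(f(u),y')=c\}$. Finally do the same on $I_u$, using at $u$ the resulting function of $f(u)$. The total error is at most $h\beta$, and \eqref{eq:dense} gives \eqref{eq:bad}.

There are fewer than $h^2/2$ pairs, and
\[
p-h\beta-\tfrac{h^2}2\big(p/h^2+h\beta\big)\ge p/2-h^3\beta>0 .
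\]
So in some outcome $\mathcal E$ holds and $a(f(u),f(v))=1-c$ for all disjoint $u\prec v$. By \eqref{eq:up} and the definition of $U$, we also have $a(f(u),f(v))=c$ whenever $u\lhd v$. The map $f$ is injective because the sets $W_k$ are disjoint. This contradicts Lemma~\ref{lem:words} for $Q'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twin}]
Take $T$ from Lemma~\ref{lem:cluster}, let $x$ be small, and let $|G|\ge x^{-3T}$. Let $S$ be $(x,T)$-clustered. A maximal set of heavy vertices at pairwise distance greater than $2x$ has at most $x^{-T}$ members, since their balls of radius $x$ are disjoint. So the heavy vertices split into at most $x^{-T}$ sets of $d_S$-diameter at most $4x$.

Cut these sets into pieces of size $\lfloor x^T|S|/4\rfloor\ge x^{2T}|G|/8$, discarding at most $|S|/4$ vertices. The pieces cover at least $|S|/4$ vertices. Hence there are at least $x^{-T}$ of them, and they form a $16x$-twin family. Rescaling $x$ gives the twin property with exponent $4T$.
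\end{proof}

\section{Proof of Theorem~\ref{thm:eh}}\label{sec:eh}

Suppose that a vertex $z$ is mixed on many sets of a twin family. We would like to move the vertices of a copy of some structure within their sets, and so prescribe their adjacency to $z$. The difficulty is that two moved vertices may both be exceptional, so that the adjacency between them changes. The next lemma excludes this.

For a pair $e$ of vertices of $K$, let $K_e$ be obtained by \emph{flipping} $e$. This means reversing the edge in a tournament, and exchanging edge and nonedge in a graph.

\begin{lemma}\label{lem:rigid}
Suppose that a hereditary class omits some structure and lacks the EH property. Then it has a hereditary subclass $\G$ without the EH property for which there are structures $H$ and $K$, and a vertex $v$ of $H$, such that:
\begin{enumerate}
\item[(a)] $J=H-v$ is a substructure of $K$, and $K$ is tame for $\G$;
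\item[(b)] every member of $\G$ is $H$-free, and is $K_e$-free for every pair $e$ of vertices of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
An omitted structure is not tame. Let $H$ be a smallest structure that is not tame, and pass to the subclass of $H$-free members. This subclass still lacks the EH property, and tame structures stay tame. For any vertex $v$ the structure $J=H-v$ is tame. Start with $K=J$, and treat the pairs $e=\{u,u'\}$ of $J$ in turn.

We claim that there is a tame $K'$ containing $K$ such that $K'_e$ is not tame. Suppose not. Then flipping the image of $e$ in any copy of $K$ inside a tame structure gives a tame structure. Let $K^{(1)}$ be a single vertex, and obtain $K^{(i+1)}$ by substituting $K^{(i)}$ for $u'$ in $K$. Let $w_1$ be the vertex of $K^{(1)}$, and let $w_{i+1}$ be the copy of $u$ created at step $i$. The structure $K^{(|H|)}$ is tame. In it, each pair $\{w_i,w_j\}$ is the image of $e$ in a copy of $K$ that contains no third vertex $w_l$. Flipping one such pair leaves the copies belonging to the other pairs intact. So we can flip any set of these pairs and keep the structure tame. In particular we can make the $w_i$ induce $H$. Then $H$ is tame, a contradiction.

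Replace $K$ by $K'$ and pass to the subclass of $K'_e$-free members, which again lacks the EH property. The conditions obtained for earlier pairs persist, since $K$ only grows. After all pairs have been treated, (a) and (b) hold.
\end{proof}

Suppose that Theorem~\ref{thm:eh} is false. Subclasses inherit the twin property, so we may fix $\G,H,J,K$ as in Lemma~\ref{lem:rigid} such that $\G$ has the twin property. All constants below depend only on these.

A set $S$ is \emph{$\xi$-restricted} if there are an ordering of $S$ and a value $c$ such that at most $\xi|S|^2$ pairs $u<u'$ have $a(u,u')\ne c$. We call such pairs \emph{wrong}.

\begin{lemma}\label{lem:pure}
There is $b$ such that the following holds for all small $\xi>0$. Let $G\in\G$, and let $I,Z\subseteq V(G)$ be disjoint with $|I|\ge\xi^{-b}$. Then $I$ has a subset $B$ with $|B|\ge\xi^b|I|$ such that either $B$ is $\xi^2$-restricted, or at most $\xi|Z|$ vertices of $Z$ are mixed on $B$.
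\end{lemma}

\begin{proof}
Since $K$ is tame, there is $m\le\xi^{-O(1)}$ such that every $K$-free member of $\G$ with $m$ vertices has $\hom\ge\xi^{-3}$. Let $x$ be a fixed power of $\xi$, high enough that $5m^2x<\xi^4$. For a suitable $b$, the twin property gives an $x$-twin family in $I$ with at least $1/x$ sets, each of size at least $\xi^b|I|$.

Suppose that each of these sets has more than $\xi|Z|$ mixed vertices in $Z$. Then some $z\in Z$ is mixed on at least a $\xi$-fraction of them. In each such set $B$ fix vertices $B(0),B(1)$ with $a(z,B(s))=s$. Choose $B_1,\dots,B_m$ independently and uniformly among these sets, and choose $u_i\in B_i$ uniformly. Each $u_j$ lies in any given $x$-fraction of the union of the family with probability at most $x/\xi$. We ask that, for all $i\ne j$:
\begin{enumerate}
\item[(1)] $B_i\ne B_j$;
\item[(2)] $u_j$ distinguishes neither $B_i(0)$ nor $B_i(1)$ from $u_i$;
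\item[(3)] at most a $\xi^3$-fraction of the pairs $(w,w')\in B_i\times B_j$ have $a(w,w')\ne a(u_i,u_j)$.
\end{enumerate}
For given $i,j$, conditions (1) and (2) fail with probability at most $x/\xi$ and $2x/\xi$ respectively. If (1) holds and $(w,w')$ is counted in (3), then $w$ distinguishes $w'$ from $u_j$, or $u_j$ distinguishes $w$ from $u_i$. For uniform $w\in B_i$ and $w'\in B_j$ this has probability at most $2x/\xi$. By Markov's inequality, (1) holds and (3) fails with probability at most $2x/\xi^4$. Since $5m^2x<\xi^4$, we can fix a choice satisfying (1)--(3) for all $i\ne j$.

Suppose that $\{u_1,\dots,u_m\}$ contains a copy of $K$. For each vertex $u_i$ of the copy of $J$ inside it, let $u_i'\in\{B_i(0),B_i(1)\}$ be joined to $z$ as the corresponding vertex of $J$ is joined to $v$ in $H$. Replace two such vertices $u_i,u_j$ by $u_i',u_j'$, and leave the other vertices of $K$ in place. By (1) and (2), the result is a copy of $K$ or of $K_e$, where $e$ is the corresponding pair. The second is excluded, so $a(u_i',u_j')=a(u_i,u_j)$. Hence the vertices $u_i'$ form a copy of $J$, and together with $z$ they form a copy of $H$. This is a contradiction.

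So $\{u_1,\dots,u_m\}$ is $K$-free, and it contains a transitive set, clique or independent set of size $\ell\ge\xi^{-3}$. Let $B$ be the union of the corresponding sets $B_i$, ordered accordingly. By (3), it has at most $\frac12(\xi^3+1/\ell)|B|^2\le\xi^2|B|^2$ wrong pairs.
\end{proof}

\begin{lemma}\label{lem:step}
There are $d$ and $\xi_0\in(0,1)$ such that the following holds for $\xi\le\xi_0$. If $G\in\G$ and $S\subseteq V(G)$ is $\xi$-restricted with $|S|\ge\xi^{-d}$, then $S$ contains either
\begin{itemize}
\item a $\xi^2$-restricted set of size at least $\xi^d|S|$, or
\item disjoint sets $B_1,\dots,B_\ell$ of size at least $\xi^d|S|$, with $\ell\ge\xi^{-1/5}$, such that $a(u,u')$ takes the same value for all $u\in B_i$, $u'\in B_j$ and $i<j$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $d=b+1$ and $\ell=\lceil\xi^{-1/5}\rceil$. Split $S$ into $\ell$ consecutive intervals of nearly equal size. Delete the vertices that lie in more than $\sqrt\xi|S|$ wrong pairs. There are at most $2\sqrt\xi|S|$ of them.

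For $i=1,\dots,\ell$ apply Lemma~\ref{lem:pure}, with $I$ the undeleted part of interval $i$ and $Z$ the union of the later intervals. If we get a $\xi^2$-restricted set, we stop. Otherwise call the resulting set $B_i$. Delete the vertices of $Z$ that are mixed on $B_i$, and those that form a wrong pair with one fixed vertex of $B_i$. The remaining vertices of $Z$ form no wrong pair with $B_i$.

Each step deletes at most $2\sqrt\xi|S|$ vertices. For small $\xi$ the total is at most $(2\ell+2)\sqrt\xi|S|\le|S|/(4\ell)$. So at every step $|I|\ge|S|/(2\ell)\ge\xi|S|\ge\xi^{-b}$, and all the sets found have size at least $\xi^d|S|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eh}]
First, there is $\delta>0$ such that every sufficiently large $G\in\G$ has a $\xi_0$-restricted set of size at least $\delta|G|$. Indeed, take $h'$ from Lemma~\ref{lem:select} with $F=H$, $h\ge1/\xi_0$ and $\zeta=\xi_0$. Split $V(G)$ into $4^{h'}$ nearly equal sets and pick a uniform vertex from each. By Ramsey's theorem, some fixed $h'$ of these random vertices satisfy the hypothesis of that lemma with a constant $\gamma$. Random subsets of equal linear size of the $h$ resulting sets give the claim. Increase $d$ so that $d\ge1$ and $\xi_0^d\le\delta$.

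Let $\psi(G)=\hom(G)$ for a tournament. For a graph let $\psi(G)$ be the product of the clique number and the independence number. In both cases $\hom(G)\le\psi(G)\le\hom(G)^2$. For sets as in the second outcome of Lemma~\ref{lem:step} we have $\psi(G)\ge\sum_i\psi(G[B_i])$.

Let $\epsilon\le1/(10d)$ be small. As $\G$ lacks the EH property, it has a smallest member $G$ with $\psi(G)<|G|^\epsilon$. Then $\psi(G)\ge2$, so $|G|>2^{1/\epsilon}$, and we may assume that $|G|$ is as large as we wish. Put $\xi_i=\xi_0^{2^i}$.

Suppose that $S_i$ is $\xi_i$-restricted, that $|S_i|\ge\xi_i^d|G|$, and that $\xi_i^{-4d}\le|G|$. This holds for $i=0$. Apply Lemma~\ref{lem:step}. By the minimality of $G$, its second outcome would give
\[
\psi(G)\ge\xi_i^{-1/5}\big(\xi_i^{2d}|G|\big)^\epsilon\ge|G|^\epsilon .
\]
So we get a $\xi_{i+1}$-restricted set $S_{i+1}$ of size at least $\xi_i^{2d}|G|=\xi_{i+1}^d|G|$.

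Continue up to the first $i$ with $\xi_i^{-4d}>|G|$. Then $\xi_i^{-2d}\le|G|$, so $|S_i|\ge\xi_i^{-d}\ge1/\xi_i$. The graph of wrong pairs on $S_i$ has average degree at most $2\xi_i|S_i|$. By Tur\'an's theorem,
\[
\psi(G)\ge\hom(G)\ge\frac{|S_i|}{2\xi_i|S_i|+1}\ge\frac1{3\xi_i}>\frac13|G|^{1/(4d)}\ge|G|^\epsilon,
\]
a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thm:tour}, \ref{thm:graph} and \ref{thm:perm}}\label{sec:end}

By Theorems~\ref{thm:twin} and \ref{thm:eh}, for every labeled poset $R$ the structures that are both $R^0$-free and $R^1$-free have the EH property.

Let $H=P^0$ be a poset tournament. Let $\widetilde P$ be the dual of $P$, with the labels reversed. Then the tournament $\widetilde P^{\,1}$ is isomorphic to $H$. If $R$ is the disjoint union of $P$ and $\widetilde P$, both $R^0$ and $R^1$ contain $H$. So every $H$-free tournament is $R^0$-free and $R^1$-free. This proves Theorem~\ref{thm:tour}.

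For graphs write $H_1=P_1^1$ and $H_2=P_2^0$, and let $R$ be the disjoint union of $P_1$ and $P_2$. Then $R^1$ contains $H_1$ and $R^0$ contains $H_2$. This proves Theorem~\ref{thm:graph}. Theorem~\ref{thm:perm} is the case $H_1=H_2$. \qed

\appendix
\section{The substitution procedure inside a hereditary class}

The following argument is that of Alon, Pach and Solymosi \cite{aps}. We include it because we need it relative to a class.

\begin{theorem}
Let $\G$ be hereditary, let $K$ and $K'$ be tame, and let $L$ be obtained by substituting $K'$ for a vertex $v$ of $K$. Then $L$ is tame.
\end{theorem}

\begin{proof}
Let $G\in\G$ be $L$-free with $n$ vertices. We may assume that $n$ is large. Put $k=|K|$ and $m=\lceil n^{1/(2k)}\rceil$. If some $m$ vertices induce a $K$-free structure, then $\hom(G)\ge n^{\Omega(1)}$ because $K$ is tame. Otherwise $G$ has at least $\binom nm/\binom{n-k}{m-k}\ge(n/m)^k$ copies of $K$. So some embedding of $K-v$ extends to an embedding of $K$ in at least $n/m^k\ge2^{-k}\sqrt n$ ways. The possible images of $v$ induce a $K'$-free member of $\G$, since $G$ is $L$-free. As $K'$ is tame, again $\hom(G)\ge n^{\Omega(1)}$.
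\end{proof}

\end{document}
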